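\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Space--Approximation Trade-offs for Arbitrary Norms in Data Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much memory a large approximation factor $\alpha$ saves in a turnstile stream when the quantity to be estimated is an \emph{arbitrary} norm on $\R^n$. To our knowledge, no sublinear bound for all norms was known below the factor $\sqrt n$ given by John's theorem. We obtain the following results.
\begin{enumerate}
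\item For $\alpha\le\sqrt n$, every norm has a linear sketch of dimension $O(n\log n/\alpha+n\log(1/\delta)/\alpha^2)$ that gives an $\alpha$-approximation with failure probability $\delta$. This is optimal up to logarithmic factors whenever $\delta\le e^{-\alpha}$.
\item For constant $\delta$, the same bound holds for asymmetric norms with a centered unit ball. For this class the worst-case space is $\tilde\Theta(n/\alpha)$ bits.
\item For monotone norms, and more generally for all monotone subadditive functions, the worst-case space is $\tilde\Theta(n/\alpha^2)$ bits.
\item For a norm taken modulo a lattice, the worst-case space is $\tilde\Theta(\min\{n,n^2/\alpha^2\})$ bits. Thus the triangle inequality alone guarantees no polynomial saving for any $\alpha\le\sqrt n$.
\end{enumerate}
\end{abstract}

\section{Introduction}

In the turnstile model, a vector $x\in\Z^n$ arrives as a stream of additive updates, and an algorithm with little memory must estimate $f(x)$ at the end. Norms have been the central examples since the work of Alon, Matias and Szegedy~\cite{AMS}. For many norms, an accurate estimate costs about as much as storing $x$. This is classical for $\ell_\infty$~\cite{BJKS}, and was recently shown for linear sketches of the nuclear norm~\cite{Yang}.

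Li, Lin, Woodruff and Zhang~\cite{LLWZ} asked how much can be saved by accepting a large approximation factor $\alpha$, and answered this for a list of classical problems. They found a saving of $\alpha^2$ for $\ell_p$ norms with $p>2$ and for cascaded norms, and a saving of $\alpha^4$ for even Schatten norms. Each of their algorithms uses the formula of the norm, for instance by replacing $\ell_p$ with a nearby $\ell_q$. This leaves the following question.

\begin{center}
\emph{Does a large approximation factor save memory for every norm, and how much does it save in the worst case?}
\end{center}

For a general norm, we know of only two earlier algorithms. One stores $x$. The other replaces the unit ball by its John ellipsoid and runs a Euclidean sketch, which gives $\alpha=O(\sqrt n)$ with $O(1)$ measurements. B\l asiok et al.~\cite{BBCKY} determined the trade-off for norms invariant under permutations and sign changes, and their bound is at most $\tilde O(n/\alpha^2)$. Andoni, Krauthgamer and Razenshteyn~\cite{AKR} characterized the norms with sketches of constant size. Barvinok~\cite{Bar} approximated every symmetric convex body by a polytope with few vertices. This compresses a vector that is known in full, but the encoding is not linear and does not support updates.

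\subsection{Our Results}

Table~\ref{tab} summarizes our bounds. They are worst-case bounds over each class; a particular function can be much easier.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|l|l|}
\hline
Class & Upper bound & Lower bound\\ \hline
All norms (sketching dimension) & $O\big(\frac{n\log n}{\alpha}+\frac{n\log(1/\delta)}{\alpha^2}\big)$, Thm~\ref{thm:norm} & $\Omega\big(\min\{n,\frac{n\log(1/\delta)}{\alpha^2\log n}\}\big)$, Thm~\ref{thm:normlb}\\
Centered asymmetric norms & $\tilde O(n/\alpha)$, Thm~\ref{thm:gauge} & $\Omega(n/\alpha)$, Thm~\ref{thm:gaugelb}\\
Monotone subadditive functions & $\tilde O(n/\alpha^2)$, Thm~\ref{thm:mono} & $\Omega(n/\alpha^2)$, \cite{BJKS}\\
Norms modulo a lattice & $\tilde O(\min\{n,n^2/\alpha^2\})$, Thm~\ref{thm:lat} & $\tilde\Omega(\min\{n,n^2/\alpha^2\})$, Thm~\ref{thm:latlb}\\ \hline
\end{tabular}
\caption{The last three rows count bits at constant failure probability. Their lower bounds hold for all one-pass algorithms, linear or not.}\label{tab}
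\end{table}

Our main result is that \emph{every} norm can be $\alpha$-approximated with $O(n\log n/\alpha)$ linear measurements, and so with $\tilde O(n/\alpha)$ bits. In particular, every norm has a sketch of dimension $o(n)$ once $\alpha/\log n\to\infty$. The bound is tight in two senses. First, when $\delta\le e^{-\alpha}$ it matches a lower bound for $\ell_\infty$ within a factor $O(\log^2n)$. In that regime $\ell_\infty$ is the hardest norm to sketch, up to logarithmic factors. Second, for constant $\delta$ it is optimal among asymmetric norms. This class includes, for any polytope, the advantage of the optimum of a streamed linear objective over its average value on the polytope.

For monotone functions the saving improves to $\alpha^2$, with no assumption of permutation invariance or homogeneity. This class contains $\ell_0$, the $\ell_p$ norms, cascaded norms of any depth, and the size of a maximum matching as a function of the edge multiplicities.

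Without convexity or monotonicity the saving can disappear. We give a translation-invariant metric on $\Z^n$, the $\ell_1$ distance to a random lattice, that needs $\tilde\Omega(n)$ bits even for a $\sqrt n$-approximation. We determine the whole trade-off for metrics of this form.

One gap remains. For origin-symmetric norms at \emph{constant} failure probability, we place the worst case between $\Omega(n/\alpha^2)$ and $\tilde O(n/\alpha)$ for $\alpha\le\sqrt n$. We close this gap only for monotone norms and for norms with a small type-2 constant.

\subsection{Our Techniques}

For general norms, we split the Gaussian measurements into two groups. From the first group we compute the vector $v$ of least norm that is consistent with them. It may be a poor estimate of $x$ in the given norm, but $x-v$ is short in the Euclidean norm, with a bound governed by the Gaussian width of the unit ball. The second group gives an unbiased estimate of $x-v$. The norm of its noise is governed by the Gaussian width of the \emph{polar} body. The $MM^*$ theorem of convex geometry provides coordinates in which the product of the two widths is $O(n\log n)$. Minimum-norm decoding~\cite{MPT} and debiasing~\cite{JM,ZZ} are both standard. The new point is that together they lose exactly this product. For small $\delta$, we also intersect with the John ellipsoid.

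For monotone functions, we construct a vector $w$ of small value that dominates every input of small value outside about $n/\alpha$ coordinates. By subadditivity, a $1/\alpha$ fraction of the exceptional coordinates already witnesses a large value. We recover such a fraction by subsampling and CountSketch, in the style of~\cite{IW}.

For the lattice lower bound, a Fourier argument of Hosseini, Lovett and Yaroslavtsev~\cite{HLY} shows that an $s$-bit algorithm sees only a sublattice of rank $O(s)$ of the dual lattice. We choose a lattice in which all such sublattices are sparse, even after some coordinates are shrunk. The reverse Minkowski theorem~\cite{RS} then shows that a short Gaussian vector on a few random coordinates looks uniform to the algorithm.

\section{Preliminaries}

\paragraph{Notation.} We write $|x|$ for the Euclidean norm and $g$ for a standard Gaussian vector in $\R^n$. Logarithms are natural, $n$ is sufficiently large, and $C,c>0$ are absolute constants. For $S\subseteq[n]$, the vector $x_S$ agrees with $x$ on $S$ and is zero elsewhere.

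A convex body $K$ with $0$ in its interior defines the \emph{asymmetric norm} $\|x\|=\min\{\lambda\ge0:x\in\lambda K\}$, which is a norm if $K=-K$. We call it \emph{centered} if $K$ or its polar body has barycenter $0$. Every norm is centered. Put
\[
\ell(K)=\E\|g\|,\qquad w(K)=\E\sup_{x\in K}\ip gx .
\]
Since $\E\max\{0,\ip\psi g\}=|\psi|/\sqrt{2\pi}$ for every $\psi$, we have
\begin{equation}\label{eq:sandwich}
\|x\|\le\sqrt{2\pi}\,\ell(K)\,|x|\qquad\text{and}\qquad |x|\le\sqrt{2\pi}\,w(K)\,\|x\| .
\end{equation}

\paragraph{Streaming model.} The coordinates of $x$ stay in $\{-M,\dots,M\}$. An $\alpha$-approximation is a number $Z$ with $f(x)\le Z\le\alpha f(x)$. The default success probability is $2/3$. The function $f$ is fixed in advance, and we charge only for the memory kept between updates. The random string is free. A linear sketch of dimension $k$ computes $Z$ from $S$ and $Sx$, where $S$ is a random $k\times n$ matrix.

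Bounds in bits depend on a dynamic range $\Phi$. For a possibly asymmetric norm we assume $|x|\le\|x\|\le\Phi|x|$. For other functions, $\Phi$ is the ratio of the largest to the smallest nonzero value on $\{-M,\dots,M\}^n$. The notations $\tilde O$ and $\tilde\Omega$ hide powers of $\log(nM\Phi)$. All our streaming lower bounds have $M,\Phi\le\poly(n)$.

\paragraph{Gap problems.} An algorithm has \emph{gap} $\gamma$ if, with probability $0.8$, it accepts when $f(x)\le1$ and rejects when $f(x)>\gamma$. Run such an algorithm on $f/r$ for the $O(\log(\gamma\Phi))$ relevant powers of two $r$, amplifying each run by a majority vote. Report $\gamma r$ for the smallest accepted $r$, or $0$ if this is below the smallest nonzero value of $f$. The result is a $2\gamma$-approximation.

\paragraph{Convex geometry.} The first fact is due to Lewis, Figiel and Tomczak-Jaegermann, and Pisier for symmetric bodies (see~\cite{Pis}). In general it is due to Bizeul~\cite{Biz}, following a polylogarithmic bound of Bizeul and Klartag~\cite{BK}. The other facts can be found in~\cite{AGM}.

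\begin{fact}[$MM^*$ theorem]\label{f:mm}
For every centered asymmetric norm, after an invertible linear change of variables, $\ell(K)\,w(K)\le Cn\log n$.
\end{fact}

\begin{fact}[Low $M^*$ estimate, in Gordon's form]\label{f:low}
Let $A$ be a $k\times n$ matrix of independent standard Gaussians. With probability at least $1-e^{-k/8}$, every $z\in(K-K)\cap\ker A$ satisfies $|z|\le16\,w(K)/\sqrt k$.
\end{fact}

\begin{fact}[John]\label{f:john}
For every norm there is a Euclidean norm $|\cdot|_J$ with $\|x\|\le|x|_J\le\sqrt n\,\|x\|$.
\end{fact}

\begin{fact}[Sudakov]\label{f:sud}
For $k\ge1$, the body $K$ is covered by at most $e^k$ Euclidean balls of radius $Cw(K)/\sqrt k$ with centers in $K$.
\end{fact}

\section{Arbitrary Norms}\label{sec:norm}

\subsection{Upper Bound}

The algorithm and the next two lemmas apply to asymmetric norms as well. The parameters are $L\ge1$, an integer $k\ge64L$, an invertible matrix $Q$, and numbers $b,m$ such that
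\begin{equation}\label{eq:bm}
\|Q^{-1}u\|\le b|u|\ \text{ for all }u,\qquad \E\|Q^{-1}g\|\le m .
\end{equation}

\begin{quote}
\textbf{Algorithm 1.}
\begin{enumerate}
\item Draw independent $k\times n$ standard Gaussian matrices $A,B$. Maintain $Ax$ and $BQx$.
\item At the end of the stream, find $v$ minimizing $\|v\|$ subject to $Av=Ax$.
\item Set $y=BQx-BQv$ and $\hat x=v+\frac1kQ^{-1}B^Ty$.
\item Return $Z=\|\hat x\|+8b\sqrt L\,|y|/k$.
\end{enumerate}
\end{quote}

\begin{lemma}\label{lem:debias}
Fix $u,\phi\in\R^n$ with $|\phi|\le b$, and let $e=\frac1kB^TBu-u$. With probability at least $1-4e^{-L}$,
\[
\tfrac k2|u|^2\le|Bu|^2\le\tfrac{3k}2|u|^2,\qquad
\|Q^{-1}e\|\le\frac{5|u|(m+b\sqrt L)}{\sqrt k},\qquad
\ip\phi e\ge-\frac{5|u|\,b\sqrt L}{\sqrt k}.
\]
\end{lemma}

\begin{proof}
Assume $u\neq0$. Let $\Pi$ be the orthogonal projection onto $u^\perp$, and let $\chi=|Bu|^2/(k|u|^2)$. The matrix $B\Pi$ is independent of $Bu$. Hence
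\[
e=(\chi-1)u+|u|\sqrt{\chi/k}\;\Pi g,
\]
where $g$ is standard Gaussian and independent of $\chi$. The chi-squared tail bound gives $|\chi-1|\le3\sqrt{L/k}\le1/2$, except with probability $2e^{-L}$. The function $\|Q^{-1}\Pi g\|$ is $b$-Lipschitz in $g$, and its mean is at most $m$ by Jensen's inequality. So it is at most $m+b\sqrt{2L}$, except with probability $e^{-L}$. Likewise $\ip\phi{\Pi g}\ge-b\sqrt{2L}$, except with probability $e^{-L}$. The claims follow from these three bounds and \eqref{eq:bm}.
\end{proof}

\begin{lemma}\label{lem:alg}
Fix $A$ such that $|Qz|\le2$ for all $z\in(K-K)\cap\ker A$. For every $x$, with probability at least $1-4e^{-L}$ over $B$,
\[
\|x\|\le Z\le\Big(1+\frac{30(m+b\sqrt L)}{\sqrt k}\Big)\|x\| .
\]
\end{lemma}

\begin{proof}
Both $x$ and $v$ lie in $\|x\|K$, and $x-v\in\ker A$. So $u=Q(x-v)$ satisfies $|u|\le2\|x\|$. It does not depend on $B$. In the notation of Lemma~\ref{lem:debias}, we have $y=Bu$ and $\hat x=x+Q^{-1}e$.

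Choose $\psi$ with $\ip\psi x=\|x\|$ and $\ip\psi{x'}\le\|x'\|$ for all $x'$. Put $\phi=Q^{-T}\psi$, so that $|\phi|\le b$ by \eqref{eq:bm}. On the event of Lemma~\ref{lem:debias},
\[
\|\hat x\|\ge\ip\psi{\hat x}=\|x\|+\ip\phi e\ge\|x\|-8b\sqrt L\,|y|/k ,
\]
which is the lower bound. On the same event,
\[
Z\le\|x\|+\|Q^{-1}e\|+10|u|\,b\sqrt{L/k}\le\|x\|+15|u|(m+b\sqrt L)/\sqrt k .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:norm}
Let $1\le\alpha\le\sqrt n$ and $0<\delta\le1/3$. Every norm on $\R^n$ has a linear sketch of dimension
\[
O\Big(\frac{n\log n}{\alpha}+\frac{n\log(1/\delta)}{\alpha^2}\Big)
\]
that gives an $\alpha$-approximation with probability at least $1-\delta$. In a stream, each measurement takes $O(\log(nM\Phi))$ bits.
\end{theorem}

\begin{proof}
Use the coordinates of Fact~\ref{f:mm}. Let $L=\log(10/\delta)$ and $r=16w(K)/\sqrt k$. Define a positive definite matrix $Q$ by
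\[
|Qz|^2=\frac{|z|^2}{r^2}+\frac{|z|_J^2}{4n}.
\]
By Facts~\ref{f:low} and~\ref{f:john}, the hypothesis of Lemma~\ref{lem:alg} holds except with probability $e^{-k/8}\le e^{-L}$.

We have $\|Q^{-1}u\|\le|Q^{-1}u|_J\le2\sqrt n\,|u|$, so we can take $b=2\sqrt n$. Since $Q^{-2}\preceq r^2I$, the vector $rg$ is distributed as $Q^{-1}g$ plus an independent centered Gaussian. By Jensen's inequality we can take $m=r\ell(K)\le Cn\log n/\sqrt k$. Lemma~\ref{lem:alg} now gives the approximation factor
\[
1+C\Big(\frac{n\log n}{k}+\sqrt{\frac{nL}{k}}\Big).
\]
For $\alpha\ge2$ this is at most $\alpha$ when $k=\lceil C'(n\log n/\alpha+nL/\alpha^2)\rceil$, and this $k$ is at least $64L$. If $\alpha<2$ or $k>n/2$, we store $x$.

It remains to bound the precision. Scale the coordinates so that $\ell(K)=1$. By \eqref{eq:sandwich}, the change of variables, the matrix $Q$, and their inverses have operator norm $\poly(n\Phi)$. Since $64L\le k\le n/2$, all singular values of $A$ and $B$ lie in $[1,3\sqrt n]$, except with probability $4e^{-L}$. Round the entries of the two sketching matrices, written in the original coordinates, to multiples of $(nM\Phi)^{-C}$. The counters then take $O(\log(nM\Phi))$ bits.

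The rounded first sketch equals $A(x+\zeta)$, where $\zeta$ does not depend on $B$ and $|\zeta|$ is an arbitrarily small inverse polynomial in $nM\Phi$. Hence $u=Q(x-v)$ is still independent of $B$, and $|u|\le2\|x\|+o(1)$. Rounding the second sketch changes $Z$ by $o(1)$. A nonzero integer input has $\|x\|\ge1$, and the zero input gives $Z=0$. So $2Z$ is an $O(\alpha)$-approximation, and we rescale $\alpha$.
\end{proof}

\begin{remark}\label{rem:type}
Suppose that the norm has Gaussian type-2 constant $T$, that is, $\E\|\sum g_ix_i\|^2\le T^2\sum\|x_i\|^2$. Choose coordinates in which the Euclidean unit ball is the smallest ellipsoid containing $K$. John's decomposition $I=\sum c_iu_iu_i^T$ has $\|u_i\|=1$ and $\sum c_i=n$, so $\E\|g\|\le T\sqrt n$. Lemma~\ref{lem:alg} applies with $Q=I$, $b=\sqrt n$ and $m=T\sqrt n$. For constant $\delta$ it gives dimension $O(T^2n/\alpha^2+1)$.
\end{remark}

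\subsection{Lower Bound}

We use a Gaussian vector with a planted spike, as in the lower bounds for frequency moments in~\cite{ANPW,GW}.

\begin{theorem}\label{thm:normlb}
Let $\alpha\ge1$ and $\delta\le1/100$. A linear sketch that $\alpha$-approximates $\|x\|_\infty$ for every $x\in\R^n$ with probability $1-\delta$ has dimension $k=\Omega(\min\{n,\ n\log(1/\delta)/(\alpha^2\log n)\})$.
\end{theorem}

\begin{proof}
Assume $k\le n/4$. Let $a=3\sqrt{\log n}$ and $\tau=6\alpha a$, and let $\gamma$ be the standard Gaussian measure. For a fixed random string, let $P$ be the orthogonal projection onto the row space of the sketch, and let
\[
D=\{x:\|x\|_\infty\le a\text{ and the output on }x\text{ is at most }\alpha a\}.
\]
We have $\E\gamma(D)\ge0.98$, so $\gamma(D)\ge1/2$ for at least half of the random strings. Fix such a string. At least half of the indices $i$ satisfy $P_{ii}\le2k/n\le1/2$. Fix such an index.

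For $x\in D$, the vector $x+\tau(I-P)e_i$ has the same sketch as $x$. Its $i$-th coordinate is at least $\tau/2-a>\alpha a$. So the algorithm fails on all of $D+\tau(I-P)e_i$. The input $g+\tau e_i$ lies in this set with probability $\gamma(D-\tau Pe_i)$. The Cauchy--Schwarz inequality gives $\gamma(D-h)\ge\gamma(D)^2e^{-|h|^2}$ for every $h$, and $|\tau Pe_i|^2=\tau^2P_{ii}$. Averaging over the random string and a uniform $i$ gives $\delta\ge\frac1{16}e^{-2\tau^2k/n}$, as required.
\end{proof}

\section{Asymmetric Norms}

\paragraph{Upper bound.} The proof of Theorem~\ref{thm:norm} used symmetry only through John's theorem, which is not needed when $\delta$ is constant.

\begin{theorem}\label{thm:gauge}
Let $1\le\alpha\le n$. Every centered asymmetric norm has an $\alpha$-approximate linear sketch of dimension $O(n\log n/\alpha)$. It can be maintained in $O((n/\alpha)\log n\log(nM\Phi))$ bits.
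\end{theorem}

\begin{proof}
Use the coordinates of Fact~\ref{f:mm}. Take $L=4$, $r=16w(K)/\sqrt k$ and $Q=I/r$. By \eqref{eq:sandwich}, condition \eqref{eq:bm} holds with $m=r\ell(K)$ and $b=\sqrt{2\pi}\,m$. Fact~\ref{f:low} and Lemma~\ref{lem:alg} give the factor $1+Cn\log n/k$. The choice of $k$ and the rounding are as in Theorem~\ref{thm:norm}.
\end{proof}

For example, let $P$ be a convex body with barycenter $p_0$. Then $\max_{p\in P}\ip px-\ip{p_0}x$ is a centered asymmetric norm, since the polar of its unit ball is $P-p_0$.

\paragraph{Lower bound.} Let $\|x\|_\triangle=\max\{x_1,\dots,x_n,-\sum_ix_i\}$. Its unit ball is the simplex with vertices $\mathbf 1$ and $\mathbf 1-(n+1)e_i$. These sum to zero, so $\|\cdot\|_\triangle$ is centered.

\begin{theorem}\label{thm:gaugelb}
For $1\le\alpha\le n/4$ and $M\ge\alpha+1$, an $\alpha$-approximation of $\|x\|_\triangle$ in $O(1)$ passes requires $\Omega(n/\alpha)$ bits.
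\end{theorem}

\begin{proof}
Let $\beta=\lfloor\alpha\rfloor+1$ and $t=\lfloor n/(\beta+1)\rfloor$. Given a set disjointness instance $a,b\in\{0,1\}^t$, the two players insert $x_i=\beta(a_i-1)+\beta b_i$ for $i\le t$, and $x_i=1$ for $i>t$. Then $-\sum_ix_i\le t\beta-(n-t)\le0$. So $\|x\|_\triangle=1$ if the sets are disjoint, and $\|x\|_\triangle=\beta>\alpha$ otherwise. Disjointness requires $\Omega(t)$ bits of communication~\cite{KS}.
\end{proof}

\section{Monotone Subadditive Functions}

In this section $f:\Z^n\to[0,\infty)$ satisfies $f(0)=0$ and $f(x+y)\le f(x)+f(y)$. It is also monotone: $f(x)\le f(y)$ whenever $|x_i|\le|y_i|$ for all $i$. Fix $\beta=2^J$ with $2\le\beta\le n$, and let $h=(n/\beta)\log_2(1+\beta M)$. Call $a\in\{-M,\dots,M\}^n$ \emph{small} if $f(a)\le1$. We need three lemmas.

\begin{lemma}\label{lem:w}
There is $w\in\Z_{\ge0}^n$ with $f(w)\le\beta$ such that every small $a$ satisfies
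\[
\sum_i\min\Big\{1,\frac{|a_i|}{w_i+1}\Big\}\le h .
\]
\end{lemma}

\begin{proof}
Start from $w=0$. While some small $a$ violates the inequality, add $(|a_i|)_i$ to $w$. Since $\log_2(1+t)\ge\min\{1,t\}$, each step increases $\sum_i\log_2(1+w_i)$ by more than $h$. After $\beta$ steps this sum would be at most $n\log_2(1+\beta M)=\beta h$. So there are fewer than $\beta$ steps, and $f(w)\le\beta$ by subadditivity.
\end{proof}

\begin{lemma}\label{lem:cs}
For an integer $s\ge1$, there is a linear sketch with $O(s\log n)$ counters and bounded integer coefficients that, on input $y\in\R^n$, either aborts or returns a vector $\hat y$. With probability $1-O(n^{-3})$, it does not abort if $\sum_i\min\{1,y_i^2\}\le s$, and any returned vector satisfies $\|\hat y-y\|_\infty\le1/4$.
\end{lemma}

\begin{proof}
Let $y_{-s}$ be $y$ with its $s$ largest entries removed. CountSketch~\cite{CCF} gives $\hat y$ with $\|\hat y-y\|_\infty\le|y_{-s}|/(20\sqrt s)$. Let $y'$ be $\hat y$ with all entries of magnitude below $3/2$ set to zero. An independent Euclidean sketch~\cite{AMS} gives a number $d$ with $|y-y'|\le d\le1.5|y-y'|$. Abort unless $y'$ is $s$-sparse and $d\le3\sqrt s$.

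If we do not abort, then $|y_{-s}|\le3\sqrt s$, which gives the error bound. Now suppose that $\sum_i\min\{1,y_i^2\}\le s$. Then $|y_{-s}|\le\sqrt s$, so the error is at most $1/20$. Every retained entry has $|y_i|>1$, so $y'$ is $s$-sparse. Also $(y_i-y_i')^2\le4\min\{1,y_i^2\}$ for every $i$, so $d\le3\sqrt s$.
\end{proof}

\begin{lemma}\label{lem:sub}
Let $F$ be a monotone subadditive function on the subsets of a finite set $H$, with $F(\emptyset)=0$ and $F(\{i\})\le2$ for all $i$. Let $R$ contain each element independently with probability $1/\beta$. If $F(H)>38\beta$, then $\Pr[F(R)>2]>0.9$.
\end{lemma}

\begin{proof}
Suppose that $\Pr[F(R)>2]\le0.9$. Reveal $R$ one element of $H$ at a time, adding the sampled elements to a block. Close the block as soon as its value exceeds $2$, and start a new one. A closed block has value at most $4$, and the last open block has value at most $2$. By monotonicity, each new block closes with conditional probability at most $0.9$. So the expected number of closed blocks is at most $9$, and $\E F(R)\le38$. Partitioning $H$ at random into $\beta$ classes gives $F(H)\le\beta\,\E F(R)\le38\beta$.
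\end{proof}

Let $v_i$ be the largest $t\in\{0,\dots,M\}$ with $f(te_i)\le1$. Every small $a$ has $|a_i|\le v_i$. Let $u^{(0)}_i$ be the largest power of two not exceeding $w_i+1$. For $1\le j\le J$, let $u^{(j)}_i$ be the largest power of two not exceeding $\max\{w_i+1,2^jv_i\}$. Put $s=\lceil8h/\beta+C\log n\rceil$.

\begin{quote}
\textbf{Algorithm 2.} For each level $j=0,\dots,J$, do the following.
\begin{enumerate}
\item Let $R_j$ contain each coordinate independently with probability $2^j/\beta$.
\item Apply Lemma~\ref{lem:cs} to the vector $y$ with $y_i=x_i/u^{(j)}_i$ for $i\in R_j$ and $y_i=0$ otherwise. Reject if it aborts.
\item Set $z_i=\lceil u^{(j)}_i\max\{0,|\hat y_i|-1/4\}\rceil$ for all $i$. Reject if $f(z)>1$.
\end{enumerate}
Accept if no level rejects.
\end{quote}

\begin{theorem}\label{thm:mono}
For $1\le\alpha\le\sqrt n$, every monotone subadditive function can be $\alpha$-approximated in one pass with $\tilde O(n/\alpha^2)$ bits.
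\end{theorem}

\begin{proof}
We show that Algorithm 2 has gap $40\beta J$. Assume that the guarantee of Lemma~\ref{lem:cs} holds at all levels. At a level $j$ that does not abort, we have $z_i\le|x_i|$ for all $i$, because $x_i$ is an integer. We also have
\begin{equation}\label{eq:half}
z_i\ge|x_i|/2\qquad\text{whenever }i\in R_j\text{ and }|x_i|\ge u_i^{(j)} .
\end{equation}

Suppose that $x$ is small. Since $|x_i|\le v_i$, for every level $j$ and every $i$,
\[
\min\{1,(x_i/u^{(j)}_i)^2\}\le4\cdot2^{-j}\min\{1,|x_i|/(w_i+1)\}.
\]
By Lemma~\ref{lem:w}, the sum $\sum_i\min\{1,y_i^2\}$ has mean at most $4h/\beta$ at each level. By a Chernoff bound it is at most $s$ with probability $1-n^{-3}$. Then no level aborts, and $f(z)\le f(x)\le1$ at every level. So the algorithm accepts.

Now suppose that $f(x)>40\beta J$. We may assume that no level aborts. The coordinates with $|x_i|\le w_i$ have total value at most $f(w)\le\beta$. Divide the other coordinates into the classes
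\[
H_0:\ |x_i|\le2v_i,\qquad H_j:\ 2^jv_i<|x_i|\le2^{j+1}v_i\quad(1\le j<J),\qquad H_J:\ |x_i|>2^Jv_i .
\]
Every $i\in H_j$ has $|x_i|\ge u^{(j)}_i$. If $j\ge1$ and $R_j$ contains some $i\in H_j$, then $z_i>v_i$ by \eqref{eq:half}, and the algorithm rejects. This happens with probability $1$ if $H_J\ne\emptyset$. It happens with probability at least $1-e^{-5}$ if $|H_j|\ge5\beta/2^j$ for some $1\le j<J$.

In the remaining case, $H_J=\emptyset$ and $f(x_{H_j})\le2^{j+1}|H_j|\le10\beta$ for $1\le j<J$. Hence $f(x_{H_0})>38\beta$. Apply Lemma~\ref{lem:sub} to $F(S)=f(x_S)$ on $H_0$. With probability $0.9$ we have $f(x_{H_0\cap R_0})>2$. By \eqref{eq:half}, this value is at most $f(2z)\le2f(z)$ at level $0$. So the algorithm rejects.

The algorithm keeps $O(Js\log n)$ counters of $O(\log(nM))$ bits each. Choose the largest $\beta$ with $80\beta J\le\alpha$, or store $x$ if there is none.
\end{proof}

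The $\ell_\infty$ norm is monotone and requires $\Omega(n/\alpha^2)$ bits~\cite{BJKS}. So Theorem~\ref{thm:mono} is tight up to logarithmic factors.

\section{Norms Modulo a Lattice}

Let $\Lambda\subset\R^n$ be a full-rank lattice, and let $f(x)=\min_{\lambda\in\Lambda}\|x-\lambda\|$ for a norm $\|\cdot\|$. This function is symmetric and subadditive. We write $\Lambda^*$ for the dual lattice.

\subsection{Upper Bound}

We combine a covering of $K$ with a test by random dual vectors, like that of Aharonov and Regev~\cite{AR}.

\begin{theorem}\label{thm:lat}
For $1\le\alpha\le n$, the function $f$ can be $\alpha$-approximated in one pass with $\tilde O(\min\{n,n^2/\alpha^2\})$ bits.
\end{theorem}

\begin{proof}
We give gap $1+O(n\log n/\sqrt k)$ with $O(k\log(nM))$ bits, for any integer $k\ge1$. Use the coordinates of Fact~\ref{f:mm}. By Fact~\ref{f:sud}, cover $K$ by at most $e^k$ balls of radius $\rho=Cw(K)/\sqrt k$ with centers in $K$. Put $\sigma=10\rho$ and $R=20\sigma\ell(K)=O(n\log n/\sqrt k)$.

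The event $\|\sigma g\|\le R$ has probability at least $0.95$. Let $\nu$ be the density on $\R^n/\Lambda$ of $\sigma g$ conditioned on this event, and let
\[
\varphi(z)=\int\sqrt{\nu(t)\nu(t+z)}\,dt .
\]
If $f(z)>2R$, the two supports are disjoint and $\varphi(z)=0$. In general $\varphi(z)$ is at least $1$ minus the total variation distance between $\nu$ and its translate. So if $z$ is within Euclidean distance $\rho$ of $\Lambda$, then $\varphi(z)\ge1-0.1-\rho/(2\sigma)=0.85$. By Parseval's identity, $\varphi(z)=\E\cos(2\pi\ip\xi z)$ for a random $\xi\in\Lambda^*$, whose law is given by the squared Fourier coefficients of $\sqrt\nu$.

Draw $N=Ck$ independent copies $\xi_1,\dots,\xi_N$, and maintain each $\ip{\xi_j}x$ modulo $1$. Accept if some center $p$ satisfies $\frac1N\sum_j\cos(2\pi\ip{\xi_j}{x-p})\ge0.4$. By Hoeffding's inequality and a union bound, with probability $0.9$ each of these averages is within $0.3$ of $\varphi(x-p)$. If $f(x)\le1$, some center has $\varphi(x-p)\ge0.85$. If $f(x)>2R+1$, every center has $\varphi(x-p)=0$.

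Finally, round the coefficients of the $N$ linear forms, in the original coordinates, to multiples of $1/(1000nM)$. This changes each cosine by less than $0.01$.
\end{proof}

\subsection{Lower Bound}

We use the following two results. In the first, a set of characters is \emph{dissociated} if no nontrivial combination with coefficients in $\{0,\pm1\}$ is zero.

\begin{fact}[Chang's inequality; see~\cite{Chang,TV}]\label{f:chang}
Let $\mu_A$ be the uniform distribution on a subset $A$ of a finite abelian group $G$. Every dissociated set $\Delta$ of characters satisfies $\sum_{\xi\in\Delta}|\hat\mu_A(\xi)|^2\le C\log(2|G|/|A|)$.
\end{fact}

\begin{fact}[Reverse Minkowski theorem~\cite{RS}]\label{f:rm}
If every sublattice of a lattice $\mathcal L\subset\R^n$ has determinant at least $1$, then $\sum_{y\in\mathcal L\setminus\{0\}}e^{-\pi t^2|y|^2}\le1/2$ for $t=10(\log n+2)$.
\end{fact}

For $J\subseteq[n]$, let $E_J$ be the diagonal matrix with entries $n^{-2}$ on $J$ and $1$ elsewhere. The next lemma is proved in Appendix~\ref{app}.

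\begin{lemma}\label{lem:random}
There is a lattice $\Gamma\subset\R^n$ of determinant $1$ with the following properties.
\begin{enumerate}
\item[(i)] For $|J|\le n/\log n$, every sublattice $\Gamma'\subset\Gamma$ of rank $1\le j\le n/\log n$ has $\det(E_J\Gamma')\ge(c_0\sqrt n)^j$, where $c_0>0$ is an absolute constant.
\item[(ii)] The lattice $\Gamma^*$ has a basis of vectors of length $O(n)$, and its nonzero vectors have length at least $1$.
\end{enumerate}
\end{lemma}

Fix such a $\Gamma$. Taking $J=\emptyset$ and $j=1$ shows that its nonzero vectors have length greater than $1$. For an integer $1\le k\le n/(16\log^2n)$, put
\[
p=\frac{16k\log^2n}{n},\qquad \theta=\frac{C_1\log n}{\sqrt n},
\]
where $C_1$ is a large constant. Let $T$ contain each coordinate independently with probability $p$. Let $D_T$ be the diagonal matrix with entries $\theta(\mathbf 1[i\in T]/p+n^{-4})^{1/2}$, and put $\rho_T(\xi)=e^{-\pi|D_T\xi|^2}$. The proof of the next lemma reweights coordinates to reduce their leverage scores, an idea from~\cite{CLMMPS}.

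\begin{lemma}\label{lem:mass}
Fix a sublattice $\Gamma_0\subset\Gamma$ of rank at most $k$. With probability at least $1-1/n$ over $T$, we have $\sum_{\xi\in\Gamma_0\setminus\{0\}}\rho_T(\xi)\le2^{-9}$.
\end{lemma}

\begin{proof}
Assume $\Gamma_0\ne\{0\}$. Let $u_1,\dots,u_n$ be the rows of a matrix whose columns are a basis of $\Gamma_0$. For $\omega\in[n^{-4},1]^n$, put $S_\omega=\sum_i\omega_iu_iu_i^T$ and $\tau_i=\omega_iu_i^TS_\omega^{-1}u_i$. Then $\sum_i\tau_i\le k$.

Let $\eta=k\log n/n$, and choose $\omega$ to minimize $\log\det S_\omega-\eta\sum_i\log\omega_i$. The derivative in $\log\omega_i$ is $\tau_i-\eta$. So $\tau_i\le\eta$ on the set $I=\{i:\omega_i>n^{-4}\}$, and $\tau_i\ge\eta$ on the set $J=\{i:\omega_i<1\}$. In particular $|J|\le k/\eta=n/\log n$.

The random matrix
\[
Y=\sum_{i\in I\cap T}\frac{\omega_i}{p}u_iu_i^T+\sum_{i\notin I}\omega_iu_iu_i^T
\]
has mean $S_\omega$. Each random summand is at most $(\eta/p)S_\omega$ in the semidefinite order, and the deterministic part can be split into pieces with the same bound. By the matrix Chernoff inequality~\cite{Tropp}, $Y\succeq S_\omega/2$ except with probability $ke^{-p/(8\eta)}\le1/n$. On this event, every $\xi\in\Gamma_0$ satisfies
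\[
\theta^{-2}|D_T\xi|^2\ \ge\ \frac12\sum_i\omega_i\xi_i^2\ \ge\ \frac12|E_J\xi|^2 .
\]
By Lemma~\ref{lem:random}(i), Fact~\ref{f:rm} applies to the lattice $E_J\Gamma_0/(c_0\sqrt n)$. For large $C_1$ we have $\theta^2c_0^2n/2\ge9t^2$. So each $\rho_T(\xi)$ is at most the ninth power of the corresponding term in Fact~\ref{f:rm}, and the sum is at most $2^{-9}$.
\end{proof}

Let $q=n^5$, and let $V$ be the basis matrix of $\Gamma^*$ from Lemma~\ref{lem:random}(ii). Define
\[
f(x)=\min_{\lambda\in q\Z^n}\|V(x-\lambda)\|_1/q .
\]
This is a norm modulo the lattice $q\Z^n$, and it has $\Phi=\poly(n)$. The map $x\mapsto Vx/q$ identifies $\Z^n/q\Z^n$ with $G=(q^{-1}\Gamma^*)/\Gamma^*$. On $G$, the function $f$ is the $\ell_1$ distance to $\Gamma^*$. The character group of $G$ is $\Gamma/q\Gamma$.

\begin{theorem}\label{thm:latlb}
Let $M\ge2n^7$ and $1\le\alpha\le cn/\log^2n$. Every one-pass algorithm that $\alpha$-approximates $f$ uses
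\[
\Omega\Big(\min\Big\{\frac{n}{\log^2n},\ \frac{n^2}{\alpha^2\log^4n}\Big\}\Big)
\]
bits, even with access to an unlimited random string.
\end{theorem}

\begin{proof}
Suppose that the algorithm uses $s\ge1$ bits. Let $k=C_2s$ for a large integer constant $C_2$. We derive a contradiction if $k\le n/(16\log^2n)$ and $\alpha\le c_1n/(\sqrt k\log^2n)$, where $c_1$ is a small constant.

\emph{The two distributions.} In the \emph{near} case, draw $T$. Then draw $z\in q^{-1}\Gamma^*$ with probability proportional to $e^{-\pi|D_T^{-1}z|^2}$, and reduce it modulo $\Gamma^*$. Let $\mu_T$ be its law on $G$ given $T$. Centered discrete Gaussians are subgaussian~\cite[Lemma 2.8]{MP}, so $\E[z_i^2\mid T]\le(D_T)_{ii}^2$. Hence
\[
\E f(z)\le\theta n(\sqrt p+n^{-2})=O(\sqrt k\log^2n).
\]
By Poisson summation,
\begin{equation}\label{eq:poisson}
0\le\hat\mu_T(\xi)\le\sum_{\xi'\in\xi+q\Gamma}\rho_T(\xi') .
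\end{equation}

In the \emph{far} case, $z$ is uniform in $G$. The lattice $q^{-1}\Gamma^*$ has a fundamental cell of volume $q^{-n}$ and $\ell_1$-diameter at most $1$. So
\[
\Pr[f(z)\le n/20]\le(2(n/20+1))^n/n!\le2^{-n}.
\]
Comparing the output with $n/20$ therefore distinguishes the two cases with advantage at least $0.3$.

\emph{The stream.} Let $N=n^2$. Insert independent uniform vectors $x_1,\dots,x_N\in\{0,\dots,q-1\}^n$. Then insert the vector $x_{N+1}\in\{0,\dots,q-1\}^n$ that represents $z-\sum_{i\le N}x_i$ in $G$. All coordinates stay below $M$, and the final value of $f$ is $f(z)$. Fix a random string that achieves advantage at least $0.3$.

Condition on the memory states after each of the first $N$ blocks. These states are independent of $T$ and $z$. Given them, $x_1,\dots,x_N$ are independent and uniform on sets $A_1,\dots,A_N\subseteq G$. The decision is $H(x_{N+1})$ for some function $H:G\to\{0,1\}$. The sequence of states has probability $\prod_i|A_i|/|G|$, and there are at most $2^{Ns}$ sequences. So, except with probability $2^{-N}$,
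\begin{equation}\label{eq:dense}
\prod_i|A_i|/|G|\ge2^{-N(s+1)} .
\end{equation}
Fix a sequence satisfying \eqref{eq:dense}, and let
\[
\Sigma=\Big\{\xi\in\Gamma/q\Gamma:\ \sum_i|\hat\mu_{A_i}(\xi)|^2\ge N/2\Big\}.
\]
Outside $\Sigma$, the AM--GM inequality gives $\prod_i|\hat\mu_{A_i}(\xi)|\le2^{-N/2}$. Given $z$, the acceptance probability is $(H*\mu_{A_1}*\dots*\mu_{A_N})(z)$. Expand this in characters and use $|\hat H|\le1$ and \eqref{eq:poisson}. The advantage between $\mu_T$ and the uniform distribution is at most
\begin{equation}\label{eq:adv}
q^n2^{-N/2}+\sum_{\xi\in\Gamma\setminus\{0\}:\ \xi\bmod q\Gamma\,\in\,\Sigma}\rho_T(\xi).
\end{equation}

\emph{Bounding the advantage.} The first term of \eqref{eq:adv} is $o(1)$. We have $D_T\succeq n^{-3}I$, and $\Gamma$ has at most $(2r+1)^n$ points of length at most $r$. So the vectors with $|\xi|>n^4$ contribute $o(1)$ to the sum.

Let $\Gamma_0$ be the lattice generated by the remaining vectors in the sum, and choose a maximal linearly independent subset $\Delta$ of these vectors. A nontrivial $\{0,\pm1\}$-combination of $\Delta$ is nonzero and has length at most $n^5$, so it is not in $q\Gamma$. Thus $\Delta$ is dissociated in $\Gamma/q\Gamma$. Summing Fact~\ref{f:chang} over $A_1,\dots,A_N$ and using \eqref{eq:dense} gives $|\Delta|N/2\le CN(s+2)$. So $\Gamma_0$ has rank at most $k$.

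The lattice $\Gamma_0$ does not depend on $T$. By Lemma~\ref{lem:mass}, its nonzero vectors contribute at most $2^{-9}$ to \eqref{eq:adv}, except with probability $1/n$ over $T$. The total advantage is therefore at most $2^{-9}+o(1)$, a contradiction.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:random}}\label{app}

Let $\Gamma$ be a Haar-random lattice of determinant $1$, and let $\kappa_i$ be the volume of the unit ball in $\R^i$. Thunder's mean value formula~\cite{Thu} (see also~\cite{Kim}) states that the expected number of primitive sublattices of rank $j<n$ and determinant at most $X$ is $a_jX^n$, where
\[
a_j=\frac1n\binom nj\prod_{i=1}^j\frac{\kappa_{n-i+1}}{\kappa_i}\cdot\frac{\zeta(i)}{\zeta(n-i+1)}
\]
and $\zeta(1)$ is read as $1$. Let $1\le j\le n/\log n$. For $i\le j$ we have $\kappa_{n-i+1}\le(4\pi e/n)^{(n-j)/2}$ and $\kappa_i\ge n^{-j/2}$. Also $\prod_{i\ge2}\zeta(i)<3$ and $n^{j^2}\le e^{jn}$. Hence
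\[
a_j\le3\cdot2^n(4\pi e)^{jn/2}\,n^{-jn/2}\,n^{j^2}\le(C/\sqrt n)^{jn}.
\]
For a small constant $c$, the probability that some sublattice of rank $j$ has determinant at most $(c\sqrt n)^j$ is therefore at most $4^{-jn}$.

For $|J|\le n/\log n$ we have $(\det E_J)^{1/n}\ge e^{-2}$, and the lattice $E_J\Gamma/(\det E_J)^{1/n}$ is again Haar-random. A union bound over $J$ and $j$ gives (i) with $c_0=ce^{-2}$, except with probability $O(2^{-n})$.

The lattice $\Gamma^*$ is also Haar-random. By the case $j=1$, it has no nonzero vector shorter than $1$, except with probability $4^{-n}$. By (i), the nonzero vectors of $\Gamma$ have length at least $c_0\sqrt n$. Banaszczyk's transference theorem~\cite{Ban} then gives $n$ linearly independent vectors of length $O(\sqrt n)$ in $\Gamma^*$. The standard conversion of these to a basis increases lengths by a factor of at most $\sqrt n$. This proves (ii). \qed

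\end{document}
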